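\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\dg}{\operatorname{d}}
\newcommand{\Id}{\operatorname{Id}}

\title[A transcendental dynamical degree]
{A polynomial automorphism of $\C^4$ with a transcendental dynamical degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a tame polynomial automorphism of $\C^4$ with integer coefficients whose largest dynamical degree is transcendental. This disproves a conjecture stated by Dang and Favre, and four is the smallest dimension in which such an example exists. The second degrees of the iterates obey a recurrence with infinitely many delays, whose coefficients count the closed walks in the square lattice.
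\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a dominant rational self-map of $\PP^k,$ for instance a polynomial automorphism of $\C^k.$ For $0\leq p\leq k,$ write $\dg_p(f)$ for the degree of the strict preimage of a generic linear subspace of codimension $p.$ The {\it dynamical degrees} of $f$ are the limits
\begin{equation*}
\lambda_p(f):=\lim_{n\to\infty}\dg_p(f^n)^{1/n}.
\end{equation*}
They exist and are invariant under birational conjugacy (see \cite{rs,ds}). A real algebraic integer $\lambda\geq 1$ is a {\it weak Perron number} if none of its Galois conjugates has modulus larger than $\lambda.$

Bellon and Viallet \cite{bv} conjectured that $\lambda_1(f)$ is always an algebraic integer. Bell, Diller and Jonsson \cite{bdj} refuted this with a rational self-map of $\PP^2$ for which $\lambda_1$ is transcendental. Birational examples were then found by Bell, Diller, Jonsson and Krieger \cite{bdjk} and, for all intermediate dynamical degrees, by Sugimoto \cite{su}. The recent preprint \cite{a3} gives a polynomial self-map of $\C^3,$ not an automorphism, for which $\lambda_2$ is transcendental.

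For polynomial automorphisms the known results point the other way. In dimension $2$ their dynamical degrees are integers, by Friedland--Milnor \cite{fm}. Extending the valuative methods of Favre--Jonsson \cite{fj}, Dang and Favre \cite{df} proved that $\lambda_1$ is algebraic whenever $\lambda_1^2>\lambda_2.$ They deduced that all dynamical degrees of a polynomial automorphism of $\C^3$ are algebraic. Following a question of Blanc and van Santen \cite{bs} about $\lambda_1,$ they stated the following (see \cite[Conjecture 2]{df}).

\begin{conj}
The dynamical degrees of a polynomial automorphism of $\C^k$ are weak Perron numbers of degree at most $k-1.$
\end{conj}

We show that from dimension $4$ on they need not even be algebraic. Put $H:=x^4-1$ and
\begin{multline}\label{eq_example}
f(x,y,u,v):=\big(y+(x^7-u^7)H,\ \ x,\\
(1+xH)u+(2+xH)Hv,\ \ xu+(1+xH)v\big).
\end{multline}
This is an automorphism of $\C^4.$ We prove that its largest dynamical degree is $\lambda=\lambda_2(f)=71.24\ldots,$ and that
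\begin{equation}\label{eq_elliptic}
\lambda(74-\lambda)=\frac{392}{\pi}\,K\Big(\frac4\lambda\Big),\qquad
K(\kappa):=\int_0^1\frac{dt}{\sqrt{(1-t^2)(1-\kappa^2t^2)}}.
\end{equation}
A theorem of Schneider on elliptic integrals then shows that $\lambda$ is transcendental.

The construction starts from the idea behind the quasi-algebraically stable maps of V.-A. Nguy\^en \cite{ng1,ng2}. For such a map a hypersurface is collapsed and reaches the indeterminacy locus after a delay $n_0.$ The common factor which is cancelled at time $n$ is the equation of this hypersurface evaluated at time $n-n_0-1.$ So the loss of degree is proportional to an earlier degree, and for $n>n_0$ the numbers $d_n=\dg_1(f^n)$ satisfy
\begin{equation}\label{eq_QAS}
d_n=d_1\cdot d_{n-1}-h\cdot d_{n-n_0-1}.
\end{equation}
Nguy\^en uses this description to construct Green currents.

An automorphism collapses no hypersurface of $\C^k,$ but the same delayed loss can be produced in codimension $2.$ We write $\dg_2(f^n)$ as a sum of pole orders over the branches at infinity of a plane curve. On each branch the pole orders obey a rule of the form (\ref{eq_QAS}). The new feature is that the delay varies with the branch: it is the length of a closed walk in a lattice. Summing over the branches brings in infinitely many delays at once.

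Recurrences with infinitely many delays are also the source of transcendence in \cite{bdj,bdjk}. There the coefficients come from a monomial map, and the conclusion rests on Diophantine approximation. Our coding of the branches by words is a formal version of the anti-integrable limit of Aubry and Abramovici \cite{aa}.

Section 2 recalls the facts that we use and states the main theorem, for a family of automorphisms containing (\ref{eq_example}). The proof occupies Section 3. Section 4 treats higher dimensions and some other members of the family.

\section{Statement of the main result}

\subsection{Degrees and periods}\label{subsection_background}
Let $f$ be a polynomial automorphism of $\C^k.$ Let $\Pi$ and $\Lambda$ be affine subspaces of $\C^k$ of dimension $p$ and $k-p$ respectively. If the pair $(\Pi,\Lambda)$ lies in a suitable dense Zariski open set, then $\Pi$ meets $f^{-1}(\Lambda)$ transversally and
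\begin{equation}\label{eq_degree}
\dg_p(f)=\#\big(\Pi\cap f^{-1}(\Lambda)\big).
\end{equation}
This is Bertini's theorem applied to the closure of the graph of $f$ in $\PP^k\times\PP^k,$ whose part at infinity has dimension less than $k.$ In particular, $\dg_1(f)$ is the largest degree of a component of $f,$ and $\dg_p(f)=\dg_{k-p}(f^{-1}).$ Moreover, $\lambda_0(f)=\lambda_k(f)=1.$

The only result of transcendence theory that we need is the following (see \cite{sc} and the survey \cite{wa}).

\begin{theorem}[Schneider]\label{thm_Schneider}
If $\omega$ is a nonzero period of a Weierstrass elliptic function with algebraic invariants, then $\omega/\pi$ is transcendental.
\end{theorem}

\subsection{The automorphisms and their degrees}\label{subsection_main}
Let $S\subset\C$ be a finite set with $q\geq 1$ elements. Put
\begin{equation*}
H(x):=\prod_{\zeta\in S}(x-\zeta),\qquad N:=q+3,\qquad m:=2q+2,\qquad d:=2q+3,
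\end{equation*}
so that $d=q+N=m+1.$ With $H=H(x),$ consider the matrix
\begin{equation}\label{eq_M}
M(x):=\begin{pmatrix}1&H\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\x&1\end{pmatrix}
\begin{pmatrix}1&H\\0&1\end{pmatrix}
=\begin{pmatrix}1+xH&(2+xH)H\\x&1+xH\end{pmatrix}.
\end{equation}
Define $f_S(x,y,u,v):=(x',y',u',v')$ by
\begin{equation}\label{eq_f}
x':=y+(x^N-u^N)H(x),\qquad y':=x,\qquad
\begin{pmatrix}u'\\v'\end{pmatrix}:=M(x)\begin{pmatrix}u\\v\end{pmatrix}.
\end{equation}
This map is obtained by applying the shear $y\mapsto y+(x^N-u^N)H(x),$ then the three shears in (\ref{eq_M}), and then the exchange of $x$ and $y.$ Hence it is a tame polynomial automorphism of $\C^4.$

Let $\nu_r$ be the number of closed walks of length $r$ with steps in $S,$ and let $G$ be the generating series of these numbers:
\begin{equation*}
\nu_r:=\#\{(\zeta_1,\ldots,\zeta_r)\in S^r:\ \zeta_1+\cdots+\zeta_r=0\},\qquad
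G(z):=\sum_{r=0}^\infty\nu_rz^r.
\end{equation*}
We have $\nu_0=1$ and $\nu_r\leq q^r,$ so $G$ converges for $|z|<1/q.$ Finally, put
\begin{equation*}
A:=q+mN,\qquad B:=qN^2.
\end{equation*}

\begin{mainthm}
Let $f=f_S$ and $D_n:=\dg_2(f^n).$
\begin{itemize}
\item[(i)] We have $\dg_1(f^n)=d^n$ for all $n,$ and $\lambda_3(f)$ is the spectral radius of
\begin{equation*}
\begin{pmatrix}q+(2q+1)N&N\\q+1&1\end{pmatrix}.
\end{equation*}
\item[(ii)] We have $D_0=1$ and
\begin{equation}\label{eq_recurrence}
D_{n+1}=A\cdot D_n-B\sum_{r=0}^{n-1}\nu_r\,D_{n-1-r},\qquad n\geq 0.
\end{equation}
\item[(iii)] $\lambda_2(f)$ is the unique zero in the interval $(A/2,A)$ of the function
\begin{equation*}
P(t):=t^2-At+B\cdot G(1/t).
\end{equation*}
\item[(iv)] Let $S=\{1,i,-1,-i\},$ so that $f$ is the map (\ref{eq_example}). Then
\begin{equation*}
\lambda_1(f)=11,\qquad 71<\lambda_2(f)<72,\qquad \lambda_3(f)=34+2\sqrt{281}<68.
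\end{equation*}
The number $\lambda=\lambda_2(f)$ satisfies (\ref{eq_elliptic}) and is transcendental.
\end{itemize}
\end{mainthm}

If $S$ has no closed walk of positive length, then (\ref{eq_recurrence}) is the recurrence (\ref{eq_QAS}) with $n_0=1,$ and $P$ is the corresponding characteristic polynomial of \cite{ng2}.

By \cite{fm,df}, no automorphism of $\C^2$ or $\C^3$ has a transcendental dynamical degree, so the dimension in (iv) is optimal. The numbers $\lambda_1(f_S)$ and $\lambda_1(f_S^{-1})$ are weak Perron numbers of degree at most $2.$ Thus our examples do not bear on the part of the Conjecture which concerns the first dynamical degree.

\section{Proof}
We fix $S,$ write $f=f_S,$ and use the notation of Subsection \ref{subsection_main}.

\begin{lem}\label{lem_first_degree}
For $n\geq1,$ the first component of $f^n$ has degree $d^n,$ and its homogeneous part of top degree is $\big(x^q(x^N-u^N)\big)^{d^{n-1}}.$ The other three components have degree less than $d^n.$
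\end{lem}
\begin{proof}
The last three components of $f$ have degree at most $m<d,$ so the case $n=1$ follows from (\ref{eq_f}). Assume the lemma for $n,$ and write $f^{n+1}=f\circ f^n.$ Its last three components have degree at most $md^n<d^{n+1}.$ In its first component, only the $d$-th power of the first component of $f^n$ reaches the degree $d^{n+1}.$
\end{proof}

Let $\cA$ be the {\it disjoint} union of $S$ and the set of $N$-th roots of unity. It is an alphabet with $d$ letters. We call the letters of the first kind {\it steps} and those of the second kind {\it resets}.

Let $w=(w_0,\ldots,w_{n-1})\in\cA^n$ be a word. We define integers $e_j=e_j(w)$ and $h_j=h_j(w)$ for $0\leq j\leq n$ by induction, starting from $e_0:=1.$ If there is a reset among $w_0,\ldots,w_{j-1},$ let $w_l$ be the last one. Put
\begin{equation}\label{eq_h}
h_j:=\begin{cases}
q\,e_l,&\text{if $l$ exists and }w_{l+1}+\cdots+w_{j-1}=0,\\
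0,&\text{otherwise,}
\end{cases}
\end{equation}
where an empty sum is $0.$ For $j<n,$ put
\begin{equation}\label{eq_e}
e_{j+1}:=\begin{cases}
e_j,&\text{if $w_j$ is a step,}\\
m\,e_j-h_j,&\text{if $w_j$ is a reset.}
\end{cases}
\end{equation}
This is the version of (\ref{eq_QAS}) which will hold on a single branch. Observe that $e_j$ and $h_j$ depend only on $w_0,\ldots,w_{j-1}.$

\begin{lem}\label{lem_words}
1) For $0\leq j\leq n$ we have $e_j\geq1$ and $0\leq h_j<qe_j.$ If $w_j$ is a reset, then $e_j<e_{j+1}\leq me_j.$\\
2) The numbers $\Sigma_n:=\sum_{w\in\cA^n}e_n(w)$ satisfy $\Sigma_0=1$ and the recurrence (\ref{eq_recurrence}).
\end{lem}
\begin{proof}
For Part 1), assume the assertions for all indices less than $j.$ Then $e_j\geq1.$ If $h_j\neq0,$ then $h_j=qe_l$ and $e_l<e_{l+1}=e_j.$ So $0\leq h_j<qe_j$ in every case. If $w_j$ is a reset, it follows that $(q+2)e_j<e_{j+1}\leq me_j.$

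For Part 2), append to a word of length $n$ one of the $q$ steps or one of the $N$ resets. By (\ref{eq_e}),
\begin{equation*}
\Sigma_{n+1}=q\Sigma_n+mN\Sigma_n-N\sum_{w\in\cA^n}h_n(w).
\end{equation*}
By (\ref{eq_h}), we have $h_n(w)\neq0$ exactly when $w$ consists of an arbitrary word $w'$ of length $n-1-r,$ then a reset, and then a closed walk of length $r,$ for some $0\leq r\leq n-1.$ This decomposition is unique, and $h_n(w)=q\,e_{n-1-r}(w').$ Hence
\begin{equation*}
\sum_{w\in\cA^n}h_n(w)=qN\sum_{r=0}^{n-1}\nu_r\,\Sigma_{n-1-r}.
\end{equation*}
The two identities give (\ref{eq_recurrence}) for $(\Sigma_n).$
\end{proof}

Our goal is to show that $D_n=\Sigma_n.$ Fix $n\geq1.$ Fix also affine functions $a(x,u)$ and $\alpha(y,u,v),$ and complex numbers $b_0,b_1,b_2.$ Consider the plane
\begin{equation}\label{eq_plane}
\Pi:=\{y=a(x,u),\ \ v=b_0+b_1x+b_2u\},
\end{equation}
with coordinates $(x,u).$ We impose the following finitely many open conditions:
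\begin{equation}\label{eq_generic}
\begin{aligned}
b_2+b_1\xi&\neq0&&\text{whenever }\xi^N=1,\\
b_2+\zeta_1+\cdots+\zeta_r&\neq0&&\text{whenever }0\leq r\leq n\text{ and }\zeta_1,\ldots,\zeta_r\in S.
\end{aligned}
\end{equation}
We will attach to each word a branch at infinity of the curve $\Pi\cap f^{-n}(\{x=\alpha(y,u,v)\}).$

Let $\cO:=\C[[s,X_0,\ldots,X_{n-1}]].$ Denote by $\mathfrak m$ its maximal ideal and by $\cO^\times$ its group of units. We will repeatedly use that
\begin{equation}\label{eq_units}
s^{k}\cO^\times+s^{k'}\cO\subset s^{k}\cO^\times\qquad\text{for integers }k<k'.
\end{equation}
Given $w\in\cA^n,$ we define elements $x_j,y_j,u_j,v_j$ of $\cO[1/s]$ as follows. Put $u_0:=1/s.$ Once $u_j$ is known, with $j<n,$ put
\begin{equation}\label{eq_x}
x_j:=\begin{cases}
w_j+u_j^{-q-1}X_j,&\text{if $w_j$ is a step,}\\
(w_j+X_j)\,u_j,&\text{if $w_j$ is a reset.}
\end{cases}
\end{equation}
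The elements $y_0,v_0$ are obtained from $x_0,u_0$ by the equations of $\Pi.$ The remaining ones are given, for $0\leq j<n,$ by
\begin{equation}\label{eq_others}
y_{j+1}:=x_j,\qquad
\begin{pmatrix}u_{j+1}\\v_{j+1}\end{pmatrix}:=M(x_j)\begin{pmatrix}u_j\\v_j\end{pmatrix},\qquad
x_n:=\alpha(y_n,u_n,v_n).
\end{equation}
The next lemma shows that each $u_j$ is invertible, so that the construction can be continued up to time $n.$ It also shows that the slope $v_j/u_j$ records the position of the walk, with an error whose order is fixed at the last reset.

\begin{lem}\label{lem_orders}
For $0\leq j\leq n$ the following properties hold, where $c_j:=v_j/u_j.$
\begin{itemize}
\item[(a)] $u_j\in s^{-e_j}\cO^\times$ and $c_j\in\cO.$
\item[(b)] If there is no reset among $w_0,\ldots,w_{j-1},$ then
\begin{equation*}
c_j\equiv c_0+w_0+\cdots+w_{j-1}\pmod{\mathfrak m}.
\end{equation*}
If $w_l$ is the last reset among them, then
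\begin{equation*}
c_j\in w_{l+1}+\cdots+w_{j-1}+s^{qe_l}\cO^\times.
\end{equation*}
\item[(c)] $c_j\in s^{h_j}\cO^\times.$
\item[(d)] $x_j,y_j,v_j\in s^{-e_j}\cO.$
\end{itemize}
\end{lem}
\begin{proof}
We have $c_0=b_0s+b_1sx_0+b_2\in\cO.$ Modulo $\mathfrak m,$ this is $b_2$ if $w_0$ is a step and $b_2+b_1w_0$ if $w_0$ is a reset. Therefore, by (\ref{eq_generic}) and (\ref{eq_h}), property (b) implies property (c) for the same index. Properties (a) and (b) hold for $j=0.$ Assume them for some $j<n,$ and let us prove them for $j+1.$

\smallskip
\noindent{\bf Case 1:} $w_j$ is a step.

Put $I:=s^{(q+1)e_j}\cO.$ By (\ref{eq_x}) we have $x_j\equiv w_j$ modulo $I,$ and hence $H(x_j)\in I.$ So (\ref{eq_M}) gives
\begin{equation*}
M(x_j)\equiv\begin{pmatrix}1&0\\w_j&1\end{pmatrix}\pmod I.
\end{equation*}
Since $c_j\in\cO,$ we get $u_{j+1}/u_j\equiv1$ and $v_{j+1}/u_j\equiv c_j+w_j$ modulo $I.$ This proves (a) and shows that $c_{j+1}\equiv c_j+w_j$ modulo $I.$ If there is no earlier reset, (b) follows at once. If $w_l$ is the last one, then $(q+1)e_j>qe_l$ by Lemma \ref{lem_words}, and (b) follows from (\ref{eq_units}).

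\smallskip
\noindent{\bf Case 2:} $w_j$ is a reset.

Now $x_j\in s^{-e_j}\cO^\times$ and $H(x_j)\in s^{-qe_j}\cO^\times.$ By (a) and (c), $v_j\in s^{h_j-e_j}\cO^\times.$ We apply the three factors of (\ref{eq_M}) one after the other. Since $0\leq h_j<qe_j,$ the second summand has the smaller power of $s$ in each of the following sums. Thus (\ref{eq_units}) gives
\begin{align*}
\widetilde u&:=u_j+H(x_j)v_j\ \in\ s^{h_j-(q+1)e_j}\cO^\times,\\
v_{j+1}&=v_j+x_j\widetilde u\ \in\ s^{h_j-(q+2)e_j}\cO^\times,\\
u_{j+1}&=\widetilde u+H(x_j)v_{j+1}\ \in\ s^{h_j-(2q+2)e_j}\cO^\times.
\end{align*}
The last exponent is $-e_{j+1},$ and $c_{j+1}\in s^{qe_j}\cO^\times.$ This proves (a) and (b).

\smallskip
Finally, (d) follows from (a) and (\ref{eq_plane}), (\ref{eq_x}), (\ref{eq_others}), because the sequence $(e_j)$ is nondecreasing.
\end{proof}

The points $(x_j,y_j,u_j,v_j)$ satisfy every equation in (\ref{eq_f}) except the first. We now choose the $X_j$ so that the first one holds too.

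\begin{lem}\label{lem_branches}
For every $w\in\cA^n$ there is a point $z_w$ of $\Pi,$ with coordinates in $\C((s))$ and with $u$-coordinate $1/s,$ such that:\\
1) $f^n(z_w)$ lies on the hyperplane $\{x=\alpha(y,u,v)\};$\\
2) the $u$-coordinate of $f^n(z_w)$ has a pole of order exactly $e_n(w)$ at $s=0,$ and its other coordinates have poles of order at most $e_n(w);$\\
3) the $d^n$ points $z_w$ are pairwise distinct.
\end{lem}
\begin{proof}
For $0\leq j<n,$ put
\begin{equation*}
E_j:=(x_j^N-u_j^N)H(x_j)+y_j-x_{j+1}.
\end{equation*}
By Lemma \ref{lem_orders}(d), we have $y_j-x_{j+1}\in s^{-e_{j+1}}\cO.$

Suppose that $w_j$ is a step. Then $e_{j+1}=e_j,$ $x_j/u_j\in s\cO$ and
\begin{equation*}
H(x_j)=u_j^{-q-1}X_j\prod_{\zeta\in S\setminus\{w_j\}}(x_j-\zeta).
\end{equation*}
Since $N-q-1=2,$ the element $F_j:=u_j^{-2}E_j$ belongs to $\cO$ and
\begin{equation}\label{eq_F_step}
F_j\equiv-H'(w_j)X_j\pmod{s\cO}.
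\end{equation}

Suppose that $w_j$ is a reset. Then $e_{j+1}\leq me_j<de_j$ and $x_j/u_j=w_j+X_j.$ Since $d=q+N,$ the element $F_j:=u_j^{-d}E_j$ belongs to $\cO$ and
\begin{equation}\label{eq_F_reset}
F_j\equiv\big((w_j+X_j)^N-1\big)(w_j+X_j)^q\pmod{s\cO}.
\end{equation}

The right hand sides of (\ref{eq_F_step}) and (\ref{eq_F_reset}) depend only on $X_j$ and have a simple zero at $X_j=0.$ So the $F_j$ vanish at the origin, and their Jacobian matrix with respect to $X_0,\ldots,X_{n-1}$ is diagonal and invertible there. By the formal implicit function theorem, the system $F_0=\cdots=F_{n-1}=0$ has a solution $X_j=X_j(s)\in s\C[[s]].$

Substitute this solution. The points $(x_j,y_j,u_j,v_j),$ $0\leq j\leq n,$ become an orbit segment of $f$ in $\C((s))^4.$ Let $z_w$ be its initial point. Part 1) holds by (\ref{eq_others}). The substitution sends $\cO$ into $\C[[s]]$ and units to units, so Part 2) follows from Lemma \ref{lem_orders}.

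Finally, the orbit of $z_w$ determines $w.$ Indeed, by (\ref{eq_x}), the letter $w_j$ is a step exactly when $x_j$ has no pole. In that case $w_j$ is the value of $x_j$ at $s=0,$ and otherwise it is the value of $x_j/u_j.$ This proves Part 3).
\end{proof}

\noindent{\bf Proof of Part (i) of the Main Theorem.}
The first assertion is contained in Lemma \ref{lem_first_degree}. For the second, recall that $\lambda_3(f)=\lambda_1(f^{-1}).$ Write $f^{-n}=(\hat x_n,\hat y_n,\hat u_n,\hat v_n)$ and $H_n:=H(\hat y_n).$ Inverting (\ref{eq_f}), we obtain $\hat x_{n+1}=\hat y_n$ and
\begin{align*}
\hat u_{n+1}&=(1+\hat y_nH_n)\hat u_n-(2+\hat y_nH_n)H_n\hat v_n,\\
\hat v_{n+1}&=-\hat y_n\hat u_n+(1+\hat y_nH_n)\hat v_n,\\
\hat y_{n+1}&=\hat x_n+(\hat u_{n+1}^N-\hat y_n^N)H_n.
\end{align*}
Put $\eta_n:=\deg\hat y_n\geq1$ and $\theta_n:=\deg\hat v_n\geq1.$ Assume that $\eta_n=\dg_1(f^{-n}),$ which is true for $n=0.$ Then $\deg\hat u_n\leq\eta_n<q\eta_n+\theta_n.$ So on each of the three lines the second summand has strictly larger degree than the first. It follows that $\deg\hat u_{n+1}=(2q+1)\eta_n+\theta_n$ and
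\begin{equation*}
\eta_{n+1}=\big(q+(2q+1)N\big)\eta_n+N\theta_n,\qquad
\theta_{n+1}=(q+1)\eta_n+\theta_n.
\end{equation*}
In particular $\eta_{n+1}=\dg_1(f^{-n-1}),$ so these relations hold for all $n.$ Their matrix has positive entries, and hence $\eta_n^{1/n}$ tends to its spectral radius.\qed

\medskip
\noindent{\bf Proof of Part (ii).}
Clearly $D_0=1.$ By Lemma \ref{lem_words}, it suffices to prove that $D_n=\Sigma_n$ for $n\geq1.$ A generic pair of affine planes of $\C^4$ consists of a plane $\Pi$ as in (\ref{eq_plane}) and a plane
\begin{equation*}
\Lambda=\{x=\alpha(y,u,v),\ \ \beta(y,u,v)=0\},
\end{equation*}
where $\alpha$ and $\beta$ are affine functions. We choose $\Pi$ and $\alpha$ so that (\ref{eq_generic}) holds, and so that $(\Pi,\Lambda)$ is generic for $f^n$ in the sense of Subsection \ref{subsection_background} for all $\beta$ in a dense Zariski open set.

The points $z_w$ of Lemma \ref{lem_branches} do not depend on $\beta.$ By Part 2) of that lemma, the coefficient of $s^{-e_n(w)}$ in $\beta(f^n(z_w))$ is a nonzero linear form in $\beta.$ So we can choose $\beta$ in the above open set such that
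\begin{equation}\label{eq_poles}
\beta(f^n(z_w))\text{ has a pole of order }e_n(w)\text{ for every }w\in\cA^n.
\end{equation}

Let $R,Q\in\C[x,u]$ be the restrictions to $\Pi$ of $(x-\alpha)\circ f^n$ and $\beta\circ f^n.$ By (\ref{eq_degree}) and transversality,
\begin{equation*}
D_n=\dim_\C\ \C[x,u]/(R,Q).
\end{equation*}
Lemma \ref{lem_first_degree} shows that $R$ is monic of degree $d^n$ in $x.$ Hence $\C[x,u]/(R)$ is a free $\C[u]$-module of rank $d^n.$ Let $\Delta\in\C[u]$ be the determinant of the multiplication by $Q$ on this module. The cokernel of this multiplication has dimension $D_n,$ so the Smith normal form gives $D_n=\deg\Delta.$

Now embed $\C[u]$ in $\C((s))$ by $u=1/s.$ By Parts 1) and 3) of Lemma \ref{lem_branches}, the $x$-coordinates of the points $z_w$ are $d^n$ distinct roots of $R(x,1/s).$ They are therefore all of its roots, and
\begin{equation*}
\Delta(1/s)=\prod_{w\in\cA^n}Q(z_w).
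\end{equation*}
Comparing the orders of the poles at $s=0$ and using (\ref{eq_poles}), we get $\deg\Delta=\sum_we_n(w)=\Sigma_n.$\qed

\medskip
\noindent{\bf Proof of Part (iii).}
The recurrence (\ref{eq_recurrence}) means that
\begin{equation}\label{eq_series}
\sum_{n=0}^\infty D_nz^n=\frac1{\Phi(z)},\qquad\text{where }\Phi(z):=1-Az+Bz^2G(z).
\end{equation}
The function $\Phi$ is holomorphic for $|z|<1/q,$ and $2/A<1/q.$ On the circle $|z|=2/A$ we have $|1-Az|\geq1,$ whereas
\begin{equation*}
|Bz^2G(z)|\leq\frac{4B}{A(A-2q)}=\frac{4qN^2}{4(q+1)^2N^2-q^2}<1.
\end{equation*}
By Rouch\'e's theorem, $\Phi$ has exactly one zero $z_0$ in the disc $|z|<2/A.$ Since $\Phi(1/A)>0>\Phi(2/A),$ this zero lies in the interval $(1/A,2/A).$ So the series (\ref{eq_series}) has radius of convergence $z_0,$ that is, $\lambda_2(f)=1/z_0.$ It remains to note that $P(t)=t^2\Phi(1/t).$\qed

\medskip
\noindent{\bf Proof of Part (iv).}
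Here $q=4,$ $N=7,$ $m=10,$ $d=11,$ $A=74$ and $B=196.$ The matrix of Part (i) has trace $68$ and determinant $32.$ This gives the values of $\lambda_1(f)$ and $\lambda_3(f).$ For $t>4$ we have $1\leq G(1/t)\leq t/(t-4),$ and therefore
\begin{equation*}
P(71)\leq-213+196\cdot\frac{71}{67}<0,\qquad P(72)\geq-144+196>0.
\end{equation*}
By Part (iii), $71<\lambda<72.$

Multiplication by $1+i$ turns the four steps into $\pm1\pm i,$ with independent signs. A walk with these steps is closed exactly when its real and imaginary parts are both closed. Hence $\nu_{2r+1}=0$ and $\nu_{2r}=\binom{2r}{r}^2.$ The classical expansion of the complete elliptic integral gives
\begin{equation*}
G(z)=\sum_{r=0}^\infty\binom{2r}{r}^2z^{2r}=\frac2\pi K(4z),\qquad 0\leq z<\frac14.
\end{equation*}
So the equation $P(\lambda)=0$ is (\ref{eq_elliptic}).

Suppose that $\lambda$ is algebraic. Then $\kappa:=4/\lambda$ is an algebraic number in $(0,1).$ The curve $Y^2=(1-T^2)(1-\kappa^2T^2)$ has genus one, and both this curve and its holomorphic differential $dT/Y$ are defined over $\overline\Q.$ Hence the periods of $dT/Y$ form the period lattice of a Weierstrass function with algebraic invariants. A loop around the segment $[-1,1]$ gives the nonzero period $4K(\kappa).$ By Theorem \ref{thm_Schneider}, $K(\kappa)/\pi$ is transcendental. But (\ref{eq_elliptic}) says that it equals the algebraic number $\lambda(74-\lambda)/392.$ This contradiction finishes the proof.\qed

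\section{Examples}

\subsection{Higher dimensions}
In this subsection $f$ is the map (\ref{eq_example}). Its second degrees $D_n$ begin with $1,$ $74,$ $5280,$ $376216.$ Since the transcendental dynamical degree of $f$ is the largest one, it persists when coordinates are added.

\begin{cor}
For every $k\geq4$ there is a tame polynomial automorphism $F$ of $\C^k,$ of degree $11$ and with integer coefficients, such that $\lambda_p(F)$ is transcendental for all $2\leq p\leq k-2.$
\end{cor}
\begin{proof}
Take $F:=f\times\Id$ on $\C^4\times\C^{k-4}.$ The product formula of Dinh--Nguy\^en \cite{dn} gives
\begin{equation*}
\lambda_p(F)=\max\{\lambda_j(f):\ 0\leq j\leq4,\ \ 0\leq p-j\leq k-4\}.
\end{equation*}
For $2\leq p\leq k-2$ the index $j=2$ is allowed. By Part (iv) of the Main Theorem it realizes the maximum.
\end{proof}

By Part (i), the extension of $f$ to $\PP^4$ is algebraically stable, that is, $\dg_1(f^n)=\dg_1(f)^n.$ No change of model makes it stable in codimension $2.$

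\begin{cor}
Let $g$ be a birational self-map of a smooth projective variety $X$ which is birationally conjugate to $f^l$ for some $l\geq1.$ Then $(g^n)^*\neq(g^*)^n$ on $H^{2,2}(X)$ for some $n\geq 1.$
\end{cor}
\begin{proof}
The number $\lambda_2(g)=\lambda_2(f)^l$ is the exponential growth rate of the norm of $(g^n)^*$ on $H^{2,2}(X)$ (see \cite{ds}). If equality held for all $n,$ it would be the modulus of an eigenvalue of $g^*$ on $H^4(X,\C).$ This operator preserves $H^4(X,\Q),$ so $\lambda_2(f)$ would be algebraic.
\end{proof}

\subsection{Walks on a line}
The Conjecture also fails among algebraic dynamical degrees. For $a\neq-1,$ let $f_a$ be the automorphism attached to $S=\{1,-a\}.$ These maps form a one-parameter family of automorphisms of $\C^4$ of degree $7,$ with $A=32$ and $B=50.$

\begin{prop}
1) $\lambda_2(f_1)$ is an algebraic integer of degree $4$ which is not a weak Perron number.\\
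2) For every integer $a\geq1$ we have $\lambda_2(f_a)<16+\sqrt{206},$ and $\lambda_2(f_a)$ tends to $16+\sqrt{206}$ as $a\to\infty.$ In particular, $\lambda_2$ takes infinitely many values in this family.
\end{prop}
\begin{proof}
By Part (iii) of the Main Theorem, $\lambda:=\lambda_2(f_a)$ lies in $(16,32)$ and satisfies
\begin{equation}\label{eq_line}
\lambda(32-\lambda)=50\,G(1/\lambda).
\end{equation}

For $a=1$ we have $G(z)=\sum_r\binom{2r}{r}z^{2r}=(1-4z^2)^{-1/2}.$ So $\lambda$ is a root of
\begin{equation*}
W(t):=(t-32)^2(t^2-4)-2500.
\end{equation*}
Modulo $3$ this polynomial is $t^4+2t^3+t+1.$ It has no root in $\mathbb F_3,$ and it is not divisible by any of the irreducible quadratics $t^2+1,$ $t^2+t+2,$ $t^2+2t+2.$ Hence $W$ is irreducible over $\Q.$ Since $W(32)<0,$ the number $\lambda$ has a real conjugate larger than $32.$ This proves Part 1).

For an integer $a\geq1,$ the shortest closed walks of positive length have length $a+1.$ Since $\nu_r\leq2^r$ and $\lambda>16,$ we get
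\begin{equation*}
1<G(1/\lambda)\leq1+\sum_{r>a}8^{-r}.
\end{equation*}
The function $t(32-t)$ is strictly decreasing on $[16,32]$ and takes the value $50$ at $t=16+\sqrt{206}.$ So Part 2) follows from (\ref{eq_line}).
\end{proof}

\end{document}
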